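\documentclass{amsart}
\usepackage{amsmath, amsfonts, amssymb, amsthm}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{chunk}[theorem]{\hspace*{-1.065ex}\bf}
\numberwithin{equation}{section}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ch}{\operatorname{ch}}
\newcommand{\del}{\partial}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\odd}{\operatorname{odd}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\HH}{\operatorname{H}}
\newcommand{\sk}{\mathsf{k}}
\newcommand{\length}{\operatorname{length}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bG}{\mathbb{G}}
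\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\NF}{\operatorname{NF}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}

\begin{document}

\title[The vanishing of Dao's eta invariant]
{The vanishing of Dao's eta invariant in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  Let $R$ be the quotient of a regular local ring by a regular
  sequence of length $c$. We prove that H.~Dao's invariant $\eta_c^R$
  vanishes, whenever it is defined, if the singular locus of $R$ has
  dimension at most $c-2$. Neither a grading nor a ground field is
  needed, and so this settles a conjecture of Moore, Piepmeyer, Spiroff,
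  and Walker. The result follows from a sharp criterion in terms of
  the loci where the two modules have infinite projective dimension.
  The same criterion proves Dao's conjecture that Hochster's
  $\theta$-invariant vanishes over every isolated hypersurface
  singularity of even dimension.
\end{abstract}

\maketitle


\section{Introduction}


Let $R = Q/(f_1, \dots, f_c)$, where $(Q,\fm)$ is a regular local ring
and $f_1, \dots, f_c$ is a regular sequence, and set $d = \dim R$.
Suppose $M$ and $N$ are finitely generated $R$-modules such that
$\Tor_j^R(M,N)$ has finite length for $j \gg 0$; this is automatic if
$R$ has an isolated singularity. The lengths in large even degrees and
those in large odd degrees are then given by two polynomials of degree
less than $c$. {\em Dao's invariant} $\eta_c^R(M,N)$ \cite{Dao3}
measures the failure of these polynomials to agree in degree $c-1$.
When $c=1$, it is half of {\em Hochster's invariant} $\theta^R(M,N)$
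\cite{Ho}.

W.~F.~Moore, G.~Piepmeyer, S.~Spiroff, and M.~Walker \cite[Theorem 4.5
and Corollary 4.7]{MPSW2} proved that $\eta_c^R$ is identically zero
when $c>1$ and $R$ is the homogeneous coordinate ring of a smooth
complete intersection in projective space. They conjectured the same
for every isolated complete intersection singularity with $c>1$
\cite[Conjecture 2.4]{MPSW2}. Walker \cite{W1} proved the conjecture
for quotients of smooth algebras over a field of characteristic zero.

The counterpart for $c=1$ is Dao's conjecture that $\theta^R$ vanishes
over an isolated hypersurface singularity of even dimension; see
\cite[3.15]{Dao1} and \cite[Conjecture 3.1(1)]{DK}. It was proven in
the graded case in \cite{MPSW1}, and in characteristic zero by
Buchweitz and van Straten \cite{BvS} and by Polishchuk and Vaintrob
\cite{PV}. Walker \cite{W2} proved it in all characteristics under
additional hypotheses, for example for a function with isolated
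critical points on a smooth variety over a perfect field.

We prove both conjectures in full, including ramified mixed
characteristic, as consequences of a theorem that does not require the
singularity to be isolated. Suppose the loci where $M$ and $N$ have
infinite projective dimension have dimensions at most $p$ and $q$,
where $0 \le p,q \le d$. Our main result is that $\eta_c^R(M,N) = 0$
whenever
\begin{equation} \label{range}
  p+q \le 2c-3, \qquad \text{or} \qquad
  p+q = 2c-2 \, \text{ and $d-p$ is even.}
\end{equation}
See Theorem \ref{main}. The two conjectures follow from the case
$p=q=0$. The range \eqref{range} is exact: for each $(c,d,p,q)$ outside
it, Example \ref{sharp} gives a ring and a pair of modules with
$\eta_c^R(M,N) \ne 0$. The theorem also shows that $\eta_c^R$ vanishes,
whenever it is defined, if $\dim \Sing R \le c-2$. This bound is
optimal for every $c>1$.

By a theorem of Dao \cite[Theorem 6.3]{Dao3}, it follows that the pairs
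in the range \eqref{range} are $c$-$\Tor$-rigid, provided $Q$ contains
a field or is unramified; see Corollary \ref{rigid}. That proviso comes
from Dao's theorem, and we do not know how to remove it. It plays no
role in the vanishing of $\eta_c^R$.

As in \cite{MPSW1, MPSW2}, the vanishing comes from the \'etale Chern
character together with a Lefschetz theorem, which for us is O.~Gabber's
local one. The difficulty is to express $\eta_c^R$ through Chern
characters when there are no Hilbert series to work with. We do this by
deforming $M$ and $N$ along two different perturbations of $f_1$, and
then multiplying the deformed modules in $K$-theory with supports. This
construction is motivated by the description of $\theta^R$ as a linking
number in \cite{BvS} and by Kn\"orrer periodicity \cite{Kn}.


\section{The $\eta_c^R$-Invariant and Generic Hypersurfaces}


In this section we fix notation and reduce the study of $\eta_c^R$ to
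that of $\theta$ over a well-chosen hypersurface. All rings are
noetherian and all modules are finitely generated.

\begin{chunk} \label{setup}
  Let $(Q,\fm,\sk)$ be a regular local ring of dimension $n$, and let
  $f_1, \dots, f_c \in \fm$ be a regular sequence with $c \ge 1$. We do
  not require $f_i \in \fm^2$. Set
  $$
  R = Q/(f_1, \dots, f_c), \qquad S = Q/(f_1), \qquad d = \dim R = n-c.
  $$
  A pair $(M,N)$ of $R$-modules is {\em $\Tor$-finite} if
  $\Tor_j^R(M,N)$ has finite length for $j \gg 0$. For such a pair and
  for $j \gg 0$, the lengths of $\Tor^R_{2j}(M,N)$ and
  $\Tor^R_{2j+1}(M,N)$ are polynomials $P_{\ev}(j)$ and $P_{\odd}(j)$
  of degree less than $c$ \cite[Theorem 4.1]{Dao3}.
\end{chunk}

\begin{defn} \cite[4.2]{Dao3}, \cite[2.2]{MPSW2}
  With $\Delta$ denoting the first difference operator, set
  $$
  \eta_c^R(M,N) = \frac{\Delta^{c-1}(P_{\ev} - P_{\odd})}{2^c \cdot c!}.
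  $$
  When $c=1$, set $\theta^R(M,N) = P_{\ev} - P_{\odd} = 2\eta_1^R(M,N)$.
\end{defn}

These invariants are additive on short exact sequences in each
variable, as long as they are defined \cite[Theorem 4.3(2)]{Dao3}. A
pair that is $\Tor$-finite over $R$ is $\Tor$-finite over $S$, and
repeated use of Dao's change of rings formula \cite[Theorem
4.3(3)]{Dao3} gives
\begin{equation} \label{etatheta}
  \theta^S(M,N) = 2^c \cdot c! \cdot \eta_c^R(M,N).
\end{equation}

\begin{chunk} \label{loci}
  For an $R$-module $M$, let $Z_R(M)$ be the set of primes at which $M$
  has infinite projective dimension over $R$, and let $\NF_R(M)$ be the
  set of primes at which it is not free over $R$. We regard both as
  closed subsets of $\Spec Q$. They coincide if $M$ is maximal
  Cohen--Macaulay (MCM). Since $R$ has finite projective dimension over
  $S$, we have
  $$
  Z_S(M) \subseteq Z_R(M) \subseteq \Sing R.
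  $$
  Suppose $Q \to Q'$ is a flat local map and $\fm Q'$ is the maximal
  ideal of $Q'$. Base change to $Q'$ preserves $\eta_c^R$. It replaces
  each of these loci by its preimage, which has the same dimension.
\end{chunk}

When $c>1$, the loci $Z_R(M)$ and $Z_R(N)$ of a $\Tor$-finite pair may
meet away from $\fm$. The next result provides a substitute for their
disjointness. Its proof uses the generic hypersurface of Orlov
\cite{Or}; see also \cite{BW}.

\begin{prop} \label{generic}
  Let $(M,N)$ be a $\Tor$-finite pair of $R$-modules. After a base
  change as in paragraph \ref{loci} and a change of the generators
  $f_1, \dots, f_c$, the ring $Q$ is complete, the field $\sk$ is
  algebraically closed, and
  \begin{equation} \label{disjoint}
    Z_R(M) \cap Z_S(N) \subseteq \{\fm\}
    \quad \text{and} \quad
    Z_S(M) \cap Z_R(N) \subseteq \{\fm\}.
  \end{equation}
\end{prop}

\begin{proof}
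  We may assume $Q$ is complete. Let $\bP = \Proj Q[T_1, \dots, T_c]$,
  with projection $\pi \colon \bP \to \Spec Q$, and let $W \subset \bP$
  be defined by $\sum T_i f_i = 0$. Write $B(M)$ for the closed set of
  points of $W$ at which $\pi^*M$ has infinite projective dimension
  over $\cO_W$.

  We claim that $Z_R(M) \subseteq \pi(B(M))$. Let $\fp \in Z_R(M)$. By
  \cite[2.4 and 2.5]{AB}, there are a flat local extension $\wt Q$ of
  $Q_\fp$ and a unimodular vector $(a_i) \in \wt Q^c$ such that $M
  \otimes_Q \wt Q$ has infinite projective dimension over $\wt
  Q/(f_a)$, where $f_a = \sum a_i f_i$. The vector defines a map $\Spec
  \wt Q \to \bP$; let $y$ be the image of the closed point. Since $f_a$
  is a non-zero-divisor, for $j>0$ we have
  $$
  \Tor_j^{\cO_{W,y}}((\pi^*M)_y, \wt Q/(f_a)) \cong
  \Tor_j^{\cO_{\bP,y}}((\pi^*M)_y, \wt Q) \cong \Tor_j^Q(M,\wt Q) = 0.
  $$
  A finite free resolution of $(\pi^*M)_y$ over $\cO_{W,y}$ would
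  therefore induce one of $M \otimes_Q \wt Q$ over $\wt Q/(f_a)$. Thus
  $y \in B(M)$, and $\pi(y) = \fp$.

  Next, $B(M) \cap B(N)$ lies in the closed fiber of $\pi$. Indeed, let
  $y$ lie over a non-maximal prime of $R$. By flatness, the high $\Tor$
  modules of $\pi^*M$ and $\pi^*N$ over $\cO_{\bP,y} \otimes_Q R$
  vanish. This ring is a quotient of $\cO_{W,y}$ by a regular sequence,
  so the change of rings sequences show that the high $\Tor$ modules
  over the hypersurface $\cO_{W,y}$ vanish as well. One of the two
  modules then has finite projective dimension over $\cO_{W,y}$ by
  \cite[Theorem 1.9]{HW}.

  Let $\xi$ be the generic point of the closed fiber. We base change to
  $Q' = \cO_{\bP,\xi}$ and replace $f_1$ by $\sum (T_i/T_1) f_i$, so
  that $S$ becomes $\cO_{W,\xi}$. A non-maximal prime of $Q'$ in the
  first intersection in \eqref{disjoint} is a point $y \ne \xi$ of
  $B(N)$ that specializes to $\xi$ and satisfies $\pi(y) \in
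  \pi(B(M))$. Lemma \ref{connected}, applied to the closure of $y$ and
  to $B(M)$, would then give a point of $B(M) \cap B(N)$ outside the
  closed fiber. So there is no such prime, and the second inclusion
  follows by symmetry. A further base change makes $Q$ complete with
  algebraically closed residue field, and it preserves
  \eqref{disjoint}.
\end{proof}


\section{Lifting Modules}


Let $\wt R$ be a local ring, and let $s = s_1, \dots, s_r$ be a regular
sequence with $\wt R/(s) = R$. A {\em lift} of an $R$-module $M$ is an
$\wt R$-module $\wt M$ on which $s$ is regular and which satisfies $\wt
M/(s)\wt M \cong M$; see \cite{ADS}. A minimal free resolution of $\wt
M$ reduces modulo $(s)$ to one of $M$, and the same holds after
localizing at a prime containing $(s)$. Hence
\begin{equation} \label{NFlift}
  \NF_{\wt R}(\wt M) \cap V(s) = \NF_R(M).
\end{equation}
A lift of an MCM module is MCM. Lifts need not exist in general, but we
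show that they do when the equation is perturbed by elements vanishing
to high order on the non-free locus.

\begin{lemma} \label{onevar}
  Let $f$ be a non-zero-divisor in the maximal ideal of a local ring
  $A$, and let $M$ be an $A/(f)$-module. Suppose multiplication by $x
  \in A$ on $M$ factors through a free $A/(f)$-module. Then $M$ lifts
  to $A[[s]]/(f+sx^2)$.
\end{lemma}

\begin{proof}
  Choose an exact sequence $0 \to \Omega \xrightarrow{a} F \to M \to 0$
  with $F$ free over $A$, and let $b \colon F \to \Omega$ be
  multiplication by $f$. Thus $ab = f$ and $ba = f$. Multiplication by
  $x$ on $M$ factors through the surjection $F/fF \to M$. Lift the
  resulting map $F \to M \to F/fF$ to an endomorphism $e$ of $F$. Then
  $e(\Omega) \subseteq fF$ and $(x-e)(F) \subseteq \Omega$, so that
  $$
  ea = f\kappa_1 \quad \text{and} \quad x-e = a\kappa_0
  $$
  for maps $\kappa_1 \colon \Omega \to F$ and $\kappa_0 \colon F \to
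  \Omega$. Since $f\kappa_1 b = eab = fe$, we have $\kappa_1 b = e$,
  and so $a\kappa_0 + \kappa_1 b = x$. Also $a(\kappa_0 a + b\kappa_1)
  = (x-e)a + ea = xa$, and so $\kappa_0 a + b \kappa_1 = x$. In other
  words, the odd endomorphisms $\del = a+b$ and $\kappa = \kappa_0 +
  \kappa_1$ of the $\bZ/2$-graded module $F \oplus \Omega$ satisfy
  $$
  \del^2 = f \quad \text{and} \quad \del\kappa + \kappa\del = x.
  $$

  The second equation implies that $\kappa^2$ commutes with $\del$. Let
  $$
  \psi = s - \kappa^2 s^2 + 2\kappa^4 s^3 - \cdots
  $$
  be the power series, with coefficients in $\bZ[\kappa^2]$ and no
  constant term, that solves $\psi + \kappa^2\psi^2 = s$. It is even,
  and it commutes with $\del$ and $\kappa$. On $(F \oplus \Omega)[[s]]$
  we therefore have
  $$
  (\del + x\kappa\psi)^2 = f + x^2\psi + x^2\kappa^2\psi^2 = f + sx^2.
  $$
  Let $\wt M$ be the cokernel of the component $\Omega[[s]] \to F[[s]]$
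  of $\del + x\kappa\psi$. It is annihilated by $f+sx^2$. Modulo $s$
  this component is the injective map $a$, so $s$ is regular on $\wt M$
  and $\wt M/s\wt M \cong M$.
\end{proof}

\begin{prop} \label{lift}
  In the setting of paragraph \ref{setup}, let $M$ be an $R$-module,
  and let $y_1, \dots, y_r \in \fm$ vanish on $\NF_R(M)$. There are
  elements $\wt y_i \in Q[[s_1, \dots, s_r]]$, each congruent modulo
  $(s)$ to a positive power of $y_i$, such that $M$ lifts to
  $$
  Q[[s_1, \dots, s_r]]/(f_1 + \textstyle\sum_i s_i \wt y_i,\, f_2, \dots, f_c).
  $$
\end{prop}

\begin{proof}
  By induction on $r$, we have a lift $M'$ to a ring $R' = Q'/(f_1',
  f_2, \dots, f_c)$ of the required form, where $Q' = Q[[s_1, \dots,
  s_{r-1}]]$. By \eqref{NFlift}, some power of $y_r$ is the constant
  term of an element $x \in Q'$ that vanishes on $\NF_{R'}(M')$. The
  module of endomorphisms of $M'$, modulo those that factor through a
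  free $R'$-module, is supported on $\NF_{R'}(M')$. After replacing $x$
  by a power, we may thus assume that $x$ annihilates this module. Now
  apply Lemma \ref{onevar} with $A = Q'/(f_2, \dots, f_c)$ and $f =
  f_1'$, and set $\wt y_r = x^2$.
\end{proof}


\section{The Chern Character and the $\theta$-Invariant}


In this section $(Q,\fm,\sk)$ is a complete regular local ring of
dimension $n$, the field $\sk$ is algebraically closed, and $\ell$ is a
prime that is invertible in $\sk$. All schemes are separated and of
finite type over some power series ring over $Q$.

\begin{chunk} \label{facts}
  For a closed subset $Y$ of a scheme $X$, we write $\HH^j_Y(X)$ for
  continuous \'etale cohomology \cite{Ja} with supports in $Y$ and
  coefficients in $\bQ_\ell$. Tate twists are suppressed by choosing
  compatible roots of unity in $Q$. These groups satisfy \'etale
  excision and are unchanged by pull-back to an affine space bundle.

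  For $X$ regular, $K^Y(X)$ denotes the Grothendieck group of bounded
  complexes of vector bundles on $X$ that are exact off $Y$. Taking
  resolutions identifies it with the Grothendieck group $G(Y)$ of
  coherent sheaves on $Y$, for any scheme structure on $Y$. We use the
  following three known results.
  \begin{enumerate}[(i)]
  \item For $X$ regular, there are homomorphisms $\ch_i^Y \colon K^Y(X)
    \to \HH_Y^{2i}(X)$, $i \ge 0$, which give the usual Chern character
    when $Y=X$. They commute with enlargement of the support and with
    pull-back along morphisms of regular schemes. For $\alpha \in
    K^Y(X)$ and $\beta \in K^{Y'}(X)$, they satisfy
    $$
    \ch_m^{Y \cap Y'}(\alpha\beta) = \sum_{i+j=m} \ch_i^Y(\alpha) \cup
    \ch_j^{Y'}(\beta).
    $$
    If $Y$ is regular of codimension $r$, then $\ch_r^Y[\cO_Y]$ is the
    fundamental class of $Y$. This goes back to Iversen \cite{Iv} and
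    Gillet \cite{Gi}; see D\'eglise \cite{De} for arbitrary regular
    schemes and $\ell$-adic coefficients.
  \item (Gabber's absolute purity theorem \cite{Fu}.) Let $X$ be
    regular. If $Y$ is a regular closed subscheme of codimension $r$
    and $Z \subseteq Y$ is closed, then the fundamental class induces
    an isomorphism $\HH_Z^{j-2r}(Y) \cong \HH_Z^j(X)$. If $Y$ is any
    closed subset of codimension at least $r$, then $\HH_Y^j(X) = 0$
    for $j<2r$.
  \item (Gabber's local Lefschetz theorem.) Let $Z \subseteq Y$ be
    closed, and suppose $\cO_{Y,z}$ is a complete intersection of
    dimension at least $\delta$ for every $z \in Z$. Then $\HH_Z^j(Y) =
    0$ for $j < \delta$. See \cite[Theorem 1.1.1]{CS} for the closed
    point of a local ring and finite coefficients. The stated form
    follows by the d\'evissage of \cite[XIV.1.8]{SGA2} and passage to
    the limit.
  \end{enumerate}
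\end{chunk}

\begin{lemma} \label{lowdegree}
  Let $R$ be as in paragraph \ref{setup}, and set $X = \Spec Q$ and $Y
  = \Spec R$. Let $M$ be an $R$-module such that $\NF_R(M)$ has
  codimension at least $\delta \ge 0$ in $Y$. Then there is an integer
  $r$ such that
  $$
  \ch_i^Y([M] - r[R]) = 0 \in \HH^{2i}_Y(X)
  \quad \text{for all } i < c + \lfloor \delta/2 \rfloor.
  $$
\end{lemma}

\begin{proof}
  If $\delta \le 1$, then the groups in question vanish by
  \ref{facts}(ii). So assume $\delta \ge 2$, and set $Z = \NF_R(M)$.
  The scheme $Y$ is strictly local, and thus \ref{facts}(iii) shows
  that $Y \setminus Z$ is connected and
  \begin{equation} \label{acyclic}
    \HH^{j}(Y \setminus Z) = 0 \quad \text{for } 0 < j \le \delta - 2.
  \end{equation}
  Let $r$ be the rank of $M$ on $Y \setminus Z$. The codimension of $Z$
  in $X$ is at least $c+\delta$. By \ref{facts}(ii), it therefore
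  suffices to prove the vanishing after restriction to $X \setminus Z$.

  We use Jouanolou's device. Let $g_1, \dots, g_m$ generate the ideal
  of $Z$ in $Q$. The affine scheme $X' = \Spec Q[u_1, \dots,
  u_m]/(1-\sum u_jg_j)$ is an affine space bundle over $X \setminus Z$.
  On the preimage $Y'$ of $Y$, the module $M$ becomes projective of
  rank $r$. By \cite[Tag 07M5]{St}, there is an \'etale map of affine
  schemes $X'' \to X'$, which is an isomorphism over $Y'$, such that
  this projective module extends to a vector bundle $P$ on $X''$.
  Pull-back gives an isomorphism $\HH^{2i}_{Y \setminus Z}(X \setminus
  Z) \cong \HH^{2i}_{Y'}(X'')$.

  On $X''$ the class $[M]-r[R]$ becomes $([P]-r)[\cO_{Y'}]$, whose
  $i$-th Chern character is
  $$
  \sum_j \ch_j([P]-r) \cup \ch_{i-j}^{Y'}[\cO_{Y'}].
  $$
  The second factor vanishes unless $i-j \ge c$, and so only the terms
  with $2j \le \delta-2$ matter. The action of $\HH^*(X'')$ on
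  $\HH^*_{Y'}(X'')$ factors through $\HH^*(Y') = \HH^*(Y \setminus Z)$.
  There the first factor vanishes, by the choice of $r$ if $j=0$ and by
  \eqref{acyclic} if $j>0$.
\end{proof}

\begin{chunk} \label{family}
  For the rest of this section we assume $n \ge 3$, and we set
  $$
  X = \Spec Q, \qquad A = Q[[v_1, \dots, v_m]], \qquad T = \Spec A.
  $$
  Let $w = \sum v_i z_i$ with $z_i \in A$, and let $\bar z_i \in Q$ be
  the constant term of $z_i$. Thus the $\bar z_i$ are the coefficients
  of the linear part of $w$. We call $w$ {\em nondegenerate} if they
  generate an $\fm$-primary ideal. Assume this is so, and set $V = V(w)
  \subset T$.

  We use the deformation of $T$ to the normal cone of $V(v)$. Set
  $$
  E = A[\eps, u_1, \dots, u_m]/(v_1 - \eps u_1, \dots, v_m - \eps u_m)
  \quad \text{and} \quad \cD = \Spec E,
  $$
  and let $\wh V \subset \cD$ be defined by $\wh w = w/\eps = \sum u_i
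  z_i$. The divisor $D = V(\eps)$ is $\Spec Q[u]$, and $V_0 = \wh V
  \cap D$ is defined in $D$ by $w_0 = \sum u_i \bar z_i$. Away from
  $D$, the pair $(\cD, \wh V)$ is $(T \times \bG_{\mathrm m}, V \times
  \bG_{\mathrm m})$. In particular, $\cD$ is regular.
\end{chunk}

\begin{lemma} \label{twoisos}
  In the setting of paragraph \ref{family}, the pull-back maps
  $$
  \HH^{2n}_{\{\fm\}}(X) \to \HH^{2n}_{V_0}(D)
  \quad \text{and} \quad
  \HH^{2n}_{\wh V}(\cD) \to
  \HH^{2n}_{V \times \bG_{\mathrm m}}(T \times \bG_{\mathrm m})
  $$
  are isomorphisms.
\end{lemma}

\begin{proof}
  The schemes $X$ and $D$ have cohomology only in degree $0$. By
  purity, the cohomology of $U = X \setminus \{\fm\}$ is $\bQ_\ell$ in
  degrees $0$ and $2n-1$ and is zero otherwise. The subscheme $J$ of
  $D$ defined by $w_0 = 1$ is an affine space bundle over $U$, and $u
  \mapsto (u/w_0, w_0)$ identifies $D \setminus V_0$ with $J \times
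  \bG_{\mathrm m}$. Hence
  $$
  \HH^j(D \setminus V_0) \cong \HH^j(U) \oplus \HH^{j-1}(U).
  $$
  Taking $j = 2n-1$ gives the first isomorphism. We also see that
  $\HH^j_{V_0}(D) = 0$ unless $j \in \{2, 2n, 2n+1\}$. Since $n \ge 3$,
  the groups $\HH^j_{V_0}(\cD) \cong \HH^{j-2}_{V_0}(D)$ vanish for $j
  = 2n$ and $j = 2n+1$. The localization sequence now gives the second
  isomorphism.
\end{proof}

\begin{defn} \label{lambda}
  Identify $\HH^{2n}_{\{\fm\}}(X)$ with $\bQ_\ell$ by sending the
  fundamental class $\ch_n^{\{\fm\}}[\sk]$ to $1$. Define $\lambda$ to
  be the composition
  $$
  \HH^{2n}_V(T) \to
  \HH^{2n}_{V \times \bG_{\mathrm m}}(T \times \bG_{\mathrm m})
  \cong \HH^{2n}_{\wh V}(\cD) \to \HH^{2n}_{V_0}(D)
  \cong \HH^{2n}_{\{\fm\}}(X) = \bQ_\ell.
  $$
\end{defn}

\begin{remark} \label{restrict}
  Let $T' \subseteq T$ be defined by the vanishing of some of the
  $v_i$, and suppose that $w$ remains nondegenerate on $T'$. The
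  deformation space of $T'$ is cut out of $\cD$ by the corresponding
  $u_i$, and every map in Definition \ref{lambda} commutes with
  restriction. Thus $\lambda$ annihilates every class whose restriction
  to $T'$ is zero.
\end{remark}

The next proof uses the constancy of $\theta$ in a family; compare
\cite{CW}.

\begin{lemma} \label{koszul}
  In the setting of paragraph \ref{family}, regard $Q = A/(v)$ as an
  $A/(w)$-module. For every $A/(w)$-module $L$, the pair $(Q,L)$ is
  $\Tor$-finite, and
  $$
  \theta^{A/(w)}(Q,L) = \lambda(\ch_n^V[L]).
  $$
\end{lemma}

\begin{proof}
  Let $\wh L$ be the $E$-submodule of $L[\eps^{\pm 1}]$ generated by
  $L$. It is annihilated by $\wh w$, the elements $\eps$ and $\eps-1$
  are each regular on it, and $\wh L/(\eps-1)\wh L = L$. Set $L_0 = \wh
  L/\eps \wh L$. Away from $D$, the class $\ch_n^{\wh V}[\wh L]$ is the
  pull-back of $\ch_n^V[L]$. Hence $\lambda(\ch_n^V[L])$ is the image
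  of $\ch_n^{V_0}[L_0]$ in $\bQ_\ell$.

  The scheme $V_0$ is a vector bundle over $X \setminus \{\fm\}$, and
  its fiber over $\fm$ is $\Spec \sk[u]$. By localization and homotopy
  invariance for $G$, there are integers $a$ and $b$ with
  $$
  [L_0] = a [\cO_{V_0}] + b [\sk[u]] \in G(V_0).
  $$
  The class $\ch_n^{V_0}[\cO_{V_0}]$ is pulled back along $w_0 \colon D
  \to \bA^1_X$ from $\HH^{2n}_{X \times \{0\}}(\bA^1_X) \cong
  \HH^{2n-2}(X) = 0$. The class $[\sk[u]]$ is the pull-back of $[\sk]$.
  Therefore $\lambda(\ch_n^V[L]) = b$.

  Let $\Lambda$ be the exterior algebra of $E^m$, graded modulo $2$.
  Equip it with the sum of contraction by $(u_1, \dots, u_m)$ and
  exterior multiplication by $(z_1, \dots, z_m)$; this is a matrix
  factorization of $\wh w$. For an $E/(\wh w)$-module $P$, we obtain a
  $\bZ/2$-graded complex $\Lambda \otimes_E P$ on which each $u_i$ and
  each $z_i$ is null-homotopic. Its homology is thus a finitely
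  generated module over $E/(u,z) = (Q/(\bar z))[\eps]$. If $\eps$ or
  $\eps-1$ annihilates $P$, then this homology has finite length, and
  we let $\chi(P)$ be the even length minus the odd length.

  For a finitely generated $(Q/(\bar z))[\eps]$-module $H$ and $e \in
  \{0,1\}$, the number
  $$
  \length H/(\eps-e)H - \length\, (0 :_H \eps-e)
  $$
  equals the length of $H$ at the prime $\fm[\eps]$, as one checks on
  the factors of a prime filtration. In particular it does not depend
  on $e$. Applying this to the homology of $\Lambda \otimes_E \wh L$,
  and using the long exact sequences for multiplication by $\eps-e$, we
  obtain $\chi(L) = \chi(L_0)$.

  The function $\chi$ is additive on $G(V_0)$. We have $\chi(\cO_{V_0})
  = 0$, because a matrix factorization of the non-zero-divisor $w_0$
  becomes exact modulo $w_0$. We have $\chi(\sk[u]) = 1$, because
  $\Lambda \otimes_E \sk[u]$ is the Koszul complex on $u$. Hence
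  $\chi(L) = b$. Finally, $\Lambda \otimes_E A/(w)$, with $\eps$ acting
  as $1$, is the periodic part of the Tate resolution of $Q$ over
  $A/(w)$; see \cite[\S 7]{Ei}. So $(Q,L)$ is $\Tor$-finite, and
  $\chi(L) = \theta^{A/(w)}(Q,L)$.
\end{proof}

We can now express $\theta$ as a cup product. The last step of the proof
is the familiar description of $\theta$ by a tensor product of matrix
factorizations; compare \cite{BvS, BMTW}.

\begin{prop} \label{formula}
  Let $h, g \in A$ have the same constant term $f \in \fm \setminus
  \{0\}$, and suppose $w = h-g$ is nondegenerate. Let $\wt M$ and $\wt
  N$ be MCM modules over $A/(h)$ and $A/(g)$, respectively, with
  reductions $M$ and $N$ modulo $(v)$. Then
  $$
  \theta^{Q/(f)}(M,N) = \sum_{i=0}^n \lambda \left( \ch_i^{V(h)}[\wt M]
    \cup \ch_{n-i}^{V(g)}[\wt N] \right),
  $$
  where supports are enlarged from $V(h) \cap V(g)$ to $V$.
\end{prop}

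\begin{proof}
  The elements $h$ and $g$ are coprime. Indeed, a common prime factor
  $\varpi$ would have a constant term $\bar\varpi \in \fm$ dividing
  $f$. Then $\varpi \notin (v)$, so $w/\varpi \in (v)$, and comparing
  linear terms shows that $\bar\varpi$ divides every $\bar z_i$. This
  is impossible, as $n \ge 3$.

  Choose $A$-free resolutions $F = (F_1 \to F_0)$ of $\wt M$ and $F' =
  (F'_1 \to F'_0)$ of $\wt N$. Let $\del$ and $\del'$ be their
  differentials, and let $\sigma$ and $\sigma'$ be null-homotopies for
  $h$ and $g$. Since $h$ is regular on $\wt N$, the complex $F
  \otimes_A F'$ resolves $L = \wt M \otimes_A \wt N$, and so $[L] =
  [\wt M][\wt N]$. By \ref{facts}(i) and Lemma \ref{koszul}, the sum in
  the statement equals $\theta^{A/(w)}(Q,L)$.

  We compute this number by resolving $L$. With the usual sign rule,
  the operator $\sigma \otimes 1 - 1 \otimes \sigma'$ on $F \otimes_A
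  F'$ is a null-homotopy for $w$, and its square is zero. By
  \cite[Theorem 7.2]{Ei}, $L$ therefore has an $A/(w)$-free resolution
  whose periodic part is the reduction modulo $w$ of the tensor product
  of matrix factorizations
  $$
  (F, \del + \sigma) \otimes_A (F', \del' - \sigma').
  $$
  Let bars denote reduction modulo $(v)$. Then the high $\Tor$ modules
  of $L$ and $Q$ over $A/(w)$ are the homology modules of the
  $\bZ/2$-graded complex $\bar F \otimes_Q \bar F'$.

  The sequence $v$ is regular on $\wt M$ and on $\wt N$, so $\bar F$
  and $\bar F'$ resolve $M$ and $N$ over $Q$. The kernel $\bar F'_1
  \oplus \del' \bar F'_1$ of the surjection $\bar F' \to N$ is a matrix
  factorization of $-f$, and it is contracted by the inverse of
  $\del'$. Thus $\bar F \otimes_Q \bar F' \to \bar F \otimes_Q N$ is a
  quasi-isomorphism. The target is the periodic resolution of $M$ over
  $Q/(f)$, tensored with $N$. Hence $\theta^{A/(w)}(Q,L) =
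  \theta^{Q/(f)}(M,N)$.
\end{proof}


\section{The vanishing of $\eta_c^R$}


The results of this section refer to the following hypotheses:
\begin{equation} \label{assumptions}
  \begin{minipage}{.85\textwidth}
    \begin{itemize}
    \item $(Q,\fm,\sk)$ is a regular local ring of dimension $n$;
    \item $R = Q/(f_1, \dots, f_c)$ and $S = Q/(f_1)$, where $f_1,
      \dots, f_c \in \fm$ is a regular sequence, $c \ge 1$, and $d =
      \dim R$;
    \item $(M,N)$ is a $\Tor$-finite pair of $R$-modules;
    \item $\dim Z_R(M) \le p$ and $\dim Z_R(N) \le q$, where $0 \le p,q
      \le d$.
    \end{itemize}
  \end{minipage}
\end{equation}

We lift each module in two stages. The first takes place over $R$ and
makes the Chern character vanish in low degrees. The second takes place
over $S$ and supplies enough directions for nondegeneracy.

\begin{lemma} \label{twostage}
  In addition to \eqref{assumptions}, suppose that $Q$ is complete,
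  $\sk$ is algebraically closed, $M$ is MCM, and $Z_S(M) \ne
  \emptyset$. Then there are finite lists of variables $s$ and $s'$, an
  element $h \in Q[[s,s']]$ with constant term $f_1$, an MCM module
  $\wt M$ over $\wt S = Q[[s,s']]/(h)$, and an integer $r$, with the
  following properties.
  \begin{enumerate}[\upshape (a)]
  \item The reduction of $\wt M$ modulo $(s,s')$ is a $2c$-th syzygy of
    $M$ over $S$.
  \item In the linear part of $h$, the coefficients of $s$ have common
    zero locus $Z_R(M)$, and those of $s'$ have common zero locus
    $Z_S(M)$.
  \item For $i < c + \lfloor (d-p)/2 \rfloor$, the class
    $\ch_i^{V(h)}([\wt M] - r[\wt S])$ restricts to zero on $V(s')$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Apply Proposition \ref{lift} to generators of the ideal of $Z_R(M) =
  \NF_R(M)$. This gives a lift $M_1$ of $M$ to a ring $R_1 =
  Q[[s]]/(h_1, f_2, \dots, f_c)$. By \eqref{NFlift} and Krull's
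  principal ideal theorem, $\NF_{R_1}(M_1)$ has codimension at least
  $d-p$ in $\Spec R_1$. Lemma \ref{lowdegree} gives an integer $r_1$
  such that the Chern character of $[M_1] - r_1[R_1]$ vanishes in the
  range stated in (c). This remains true when the support is enlarged
  to $V(h_1)$.

  Set $S_1 = Q[[s]]/(h_1)$, and let $M_2$ be a $2c$-th syzygy of $M_1$
  over $S_1$. It is MCM, and it lifts a $2c$-th syzygy of $M$ over $S$.
  In $G(S_1)$, the class $[M_2]-[M_1]$ is a multiple of $[S_1]$. So is
  $[R_1]$, since $R_1$ has a finite free resolution over $S_1$. Hence
  there is an integer $r$ with
  $$
  [M_2] - r[S_1] = [M_1] - r_1[R_1] \in G(S_1).
  $$

  By \eqref{NFlift}, we have $\NF_{S_1}(M_2) \cap V(s) = Z_S(M)$. Apply
  Proposition \ref{lift} once more, now to the hypersurface $S_1$, the
  module $M_2$, and generators of the ideal of $\NF_{S_1}(M_2)$ in
  $Q[[s]]$. We obtain $h$ and a lift $\wt M$ of $M_2$ satisfying (a)
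  and (b). The restriction of $[\wt M] - r[\wt S]$ to $V(s')$ is $[M_2]
  - r[S_1]$, which gives (c).
\end{proof}

We now come to our main result.

\begin{theorem} \label{main}
  Assume \eqref{assumptions}. If $p+q \le 2c-3$, or if $p+q = 2c-2$ and
  $d-p$ is even, then $\eta_c^R(M,N) = 0$.
\end{theorem}

\begin{proof}
  A check of parities shows that the hypothesis is equivalent to
  \begin{equation} \label{floors}
    \left\lfloor \frac{d-p}{2} \right\rfloor +
    \left\lfloor \frac{d-q}{2} \right\rfloor > d-c.
  \end{equation}
  If $d=0$, then $G(R) \otimes \bQ$ is spanned by $[R]$, and
  $\eta_c^R$ vanishes by additivity, as observed in \cite[Corollary
  4.7]{MPSW2}. Since \eqref{floors} fails for $d=c=1$, we may assume $n
  = d+c \ge 3$.

  By Proposition \ref{generic}, we may assume that $Q$ is complete,
  $\sk$ is algebraically closed, and \eqref{disjoint} holds. By
  \eqref{etatheta}, it suffices to show that $\theta^S(M,N) = 0$. This
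  is clear if $Z_S(M)$ or $Z_S(N)$ is empty, so assume both contain
  $\fm$. Replacing $M$ and $N$ by high even syzygies over $R$ changes
  neither $\theta^S(M,N)$ nor the loci $Z_R$ and $Z_S$. Thus we may
  also assume that both modules are MCM over $R$.

  Let $(s,s',h,\wt M,r)$ and $(t,t',g,\wt N,r')$ be the data that Lemma
  \ref{twostage} provides for $M$ and for $N$. Extend scalars to $A =
  Q[[s,s',t,t']]$, and set $T = \Spec A$ and
  $$
  w = h-g, \qquad
  \alpha = [\wt M] - r[A/(h)], \qquad
  \beta = [\wt N] - r'[A/(g)].
  $$
  By Lemma \ref{twostage}(b) and \eqref{disjoint}, the element $w$ is
  nondegenerate on $T$. It is also nondegenerate on $V(s')$ and on
  $V(t')$, since there its linear coefficients have common zero loci
  $Z_R(M) \cap Z_S(N)$ and $Z_S(M) \cap Z_R(N)$, respectively.

  The pairing $\theta^S$ vanishes on free modules and is unchanged by
  taking even syzygies. So Lemma \ref{twostage}(a) and Proposition
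  \ref{formula}, applied to each of the four terms of $\alpha\beta$,
  give
  \begin{equation} \label{sum}
    \theta^S(M,N) = \sum_{i=0}^n \lambda \left( \ch_i^{V(h)}(\alpha)
      \cup \ch_{n-i}^{V(g)}(\beta) \right).
  \end{equation}
  Set $a = c + \lfloor (d-p)/2 \rfloor$ and $b = c + \lfloor (d-q)/2
  \rfloor$. By Lemma \ref{twostage}(c), the $i$-th cup product in
  \eqref{sum} restricts to zero on $V(s')$ if $i<a$, and it restricts
  to zero on $V(t')$ if $n-i<b$. In either case $\lambda$ annihilates
  it, by Remark \ref{restrict}. Inequality \eqref{floors} says that
  $a+b>n$, so every $i$ falls under one of these two cases. Therefore
  $\theta^S(M,N) = 0$.
\end{proof}

The following example shows that the numerical hypothesis of the Theorem
cannot be relaxed for any value of $(c,d,p,q)$.

\begin{example} \label{sharp}
  Let $c \ge 1$ and $0 \le p,q \le d$ be integers for which
  \eqref{floors} fails. Set $a = d - \lfloor (d-p)/2 \rfloor$ and $b =
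  d+c-a$. Then
  $$
  c \le a,b \le d, \qquad 2a-d-1 \le p, \qquad 2b-d-1 \le q.
  $$
  Let $\sk$ be an algebraically closed field, let $Q = \sk[[x_1, \dots,
  x_a, y_1, \dots, y_b]]$, and let $f_1, \dots, f_c$ be general bilinear
  forms in $x$ and $y$. Their zero set has codimension $c$ where $x \ne
  0$ and $y \ne 0$, and the subspaces $x=0$ and $y=0$ have dimension at
  most $d$. So $R = Q/(f_1, \dots, f_c)$ is a complete intersection of
  dimension $d$.

  Set $M = R/(y)$ and $N = R/(x)$. Then $M \otimes N = \sk$ and
  $\Tor_j^Q(M,N) = 0$ for $j>0$. The change of rings sequence shows
  that $\Tor_j^S(M,N)$ is $\sk$ for even $j$ and zero for odd $j$.
  Hence, by \eqref{etatheta},
  $$
  \eta_c^R(M,N) = \frac{1}{2^c \cdot c!} \ne 0.
  $$

  The variety defined by the $f_i$ is smooth at a point $(x,0)$ unless
  $\sum T_i f_i(x,-) = 0$ for some $T \ne 0$. This condition consists
  of $b$ general equations of bidegree $(1,1)$ on $\bP^{c-1} \times
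  \bP^{a-1}$. It follows that
  $$
  \dim Z_R(M) \le \max\{0,\, a+c-b-1\} = \max\{0,\, 2a-d-1\} \le p.
  $$
  In the same way, $\dim Z_R(N) \le q$.
\end{example}

\begin{corollary} \label{singular}
  Let $R$ be as in \eqref{assumptions}. If $\dim \Sing R \le c-2$, or
  if $\dim \Sing R = c-1$ and $\dim Q$ is odd, then $\eta_c^R(M,N) = 0$
  for every $\Tor$-finite pair $(M,N)$.
\end{corollary}

\begin{proof}
  There is nothing to prove if $R$ is regular. Otherwise, take $p = q =
  \dim \Sing R$ in Theorem \ref{main}.
\end{proof}

The bound $c-2$ is optimal. The singular locus of $R =
\sk[[x,y]]/(x_1y_1, \dots, x_cy_c)$ has dimension $c-1$, and the
computation in Example \ref{sharp} gives $\eta_c^R(R/(y),R/(x)) \ne 0$.
For $c=2$ this is the ring in the example of Jorgensen and Celikbas; see
\cite[Example 2.6]{MPSW2}.

The next corollary proves \cite[Conjecture 2.4]{MPSW2} and
\cite[Conjecture 3.1(1)]{DK}. As in \cite[\S 2]{MPSW2}, the ring in its
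first part need not be local.

\begin{corollary} \label{conjectures}
  \leavevmode
  \begin{enumerate}[\upshape (1)]
  \item Let $R$ be the quotient of a regular noetherian ring by a
    regular sequence of length $c>1$, and suppose $\Sing R$ is a finite
    set of maximal ideals. Then $\eta_c^R(M,N) = 0$ for all finitely
    generated $R$-modules $M$ and $N$.
  \item Let $R$ be a local hypersurface of even dimension with an
    isolated singularity. Then $\theta^R(M,N) = 0$ for all finitely
    generated $R$-modules $M$ and $N$.
  \end{enumerate}
\end{corollary}

\begin{proof}
  In (1), the invariant is the sum of the invariants of the
  localizations at the singular points. Both parts thus follow from
  Theorem \ref{main} with $p=q=0$.
\end{proof}

\begin{corollary} \label{rigid}
  Assume the hypotheses of Theorem \ref{main}, and suppose the
  completion of $Q$ is a power series ring over a field or over a
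  discrete valuation ring. Then $(M,N)$ is $c$-$\Tor$-rigid: if
  $\Tor_j^R(M,N) = 0$ for $i \le j < i+c$, where $i \ge 0$, then
  $\Tor_j^R(M,N) = 0$ for all $j \ge i$. In particular, for such $Q$,
  every pair of $R$-modules is $c$-$\Tor$-rigid when $R$ has an
  isolated singularity and either $c>1$ or $d$ is even.
\end{corollary}

\begin{proof}
  For such $Q$, a $\Tor$-finite pair with $\eta_c^R(M,N) = 0$ is
  $c$-$\Tor$-rigid by \cite[Theorem 6.3]{Dao3}.
\end{proof}

\appendix
\section{Applying Grothendieck's Connectedness Theorem}

This appendix proves the geometric fact used in Proposition
\ref{generic}. The argument adapts the passage to affine cones that is
used to prove the Fulton--Hansen theorem; see \cite{FL}. It rests on
Grothendieck's connectedness theorem \cite[XIII.2.1]{SGA2},
\cite[Theorem 3.3]{HH}: if $I$ is a proper ideal generated by $c$
elements in a complete local domain of dimension at least $c+2$, then
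the punctured spectrum of the quotient by $I$ is connected.

\begin{lemma} \label{connected}
  Let $(Q,\fm,\sk)$ be a complete local ring, and let $\pi \colon
  \bP^{c-1}_Q \to \Spec Q$ be the projection. Let $B$ and $C$ be closed
  subsets of $\bP^{c-1}_Q$ with $\pi(B) \subseteq \pi(C)$. If $B$ is
  irreducible and strictly contains the closed fiber, then $B \cap C$
  is not contained in the closed fiber.
\end{lemma}

\begin{proof}
  The projection $B \times_Q C \to B$ is proper and surjective, so some
  irreducible component $B'$ of $B \times_Q C$ maps onto $B$. Let
  $\Gamma$ be the bihomogeneous coordinate ring of $B'$ with its
  reduced structure. It is a domain and a quotient of $Q[T_1, \dots,
  T_c, T_1', \dots, T_c']$. Grade it by total degree. Its completion
  $\wh\Gamma = \prod_j \Gamma_j$ at the maximal ideal $\fm\Gamma +
  \Gamma_+$ is again a domain.

  The closed fiber of $B'$ maps onto $\bP^{c-1}_\sk$, and so it has
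  dimension at least $c-1$. Hence $\dim \wh\Gamma/\fm\wh\Gamma \ge
  c+1$. Since $B$ is not contained in the closed fiber, we have $\dim
  \Gamma_0 > 0$ and $\fm\wh\Gamma \ne 0$. Thus $\dim \wh\Gamma \ge
  c+2$.

  Set $I = (T_1 - T_1', \dots, T_c - T_c') \subseteq \Gamma_+$, and
  suppose that $B \cap C$ lies in the closed fiber. A prime of $\Gamma$
  that contains $I$ but not $\Gamma_+$ determines a point of $B \cap
  C$, and so it contains $\fm$. Therefore
  $$
  V(I) = V(\Gamma_+) \cup V(I + \fm\Gamma)
  $$
  in $\Spec \Gamma$, and hence also in $\Spec \wh\Gamma$. The two sets
  on the right meet only in the closed point. The first has dimension
  $\dim \Gamma_0 > 0$, and the second has dimension at least $(c+1)-c =
  1$. So the punctured spectrum of $\wh\Gamma/I\wh\Gamma$ is
  disconnected, contrary to the connectedness theorem.
\end{proof}

\end{document}
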